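# Polynomial-time Arthur–Merlin automata recognize only regular languages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dwork and Stockmeyer asked whether a public-coin interactive proof with a two-way finite-state verifier, running in polynomial expected time, can recognize a nonregular language. We prove that it cannot. A k-state verifier for a nonregular language needs time $2^{\Omega(n^{1/(2k)})}$ infinitely often, even when it referees two competing provers. The order $1/k$ of the exponent is optimal. Polynomial-time verifiers with $o(\log\log n)$ work space also recognize only regular languages. The proof describes a cut in the input by a backward invariant, combines nearby invariants by concave rescaling, and uses Sperner's lemma to bound the rank of the language's Hankel matrix.

## 1. Introduction

### 1.1 The problem and previous results

Freivalds [5] showed that a two-way probabilistic finite automaton (2pfa) can recognize $\{a^nb^n\}$ with bounded error in exponential expected time. Greenberg and Weiss [7] showed that this language requires exponential time. Dwork and Stockmeyer [3] proved that a 2pfa for any nonregular language needs time $2^{n^{\Omega(1)}}$ infinitely often; see also Kaņeps and Freivalds [8]. It is also shown in [3] that probabilistic machines using polynomial time and $o(\log\log n)$ space recognize only regular languages.

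Dwork and Stockmeyer [4] also studied 2pfa's that interact with a prover. With private coins, such verifiers recognize nonregular languages in polynomial time. With public coins and no time bound, they are strictly stronger than 2pfa's, although they cannot verify palindromes. The remaining case was left open:

> Is every language in AM(ptime-2pfa) regular?

Here AM(ptime-2pfa), also called 2NPFA-polytime, is the class of languages with bounded-error public-coin proofs whose verifier is a 2pfa running in polynomial expected time.

The best previous results are due to Condon, Hellerstein, Pottle and Wigderson [2]. They proved that the answer is yes if the input head is one-way. For a two-way head, they proved that L is regular if **both L and its complement** are in the class.

Regularity is also known when the verifier tosses only a constant number of public coins [6, 11]. Zheng, Qiu and Gruska [16] record the general question as open, and to my knowledge it has remained so.

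### 1.2 The model

We use a more general model with two competing provers. A *game automaton* has a set Q of k nonhalting states and an initial state $q_0$. Each state is owned by one of two players, Max and Min. An input w over a finite alphabet Σ is written as $\vdash w\dashv$ in cells $0,\dots,|w|+1$.

For each state and tape symbol there is a finite nonempty set of *actions*. An action is a probability distribution on
$$(Q\times\{-1,0,1\})\cup\{\mathrm{acc},\mathrm{rej}\}.$$
The probabilities may be arbitrary reals, and no action moves the head off the tape.

Play starts in the configuration $c_0=(q_0,0)$. At each step the owner of the current state chooses an action, knowing the input and the whole history. The outcome is sampled from that action.

Let $\operatorname{val}_T(w)$ be the supremum over Max's strategies of the infimum over Min's strategies of the probability of acceptance within T steps. Define $\operatorname{val}(w)$ in the same way, with no deadline.

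The automaton *verifies L in time T(n)* if there are constants θ and $0<\gamma\le1$ such that
$$w\in L\ \Rightarrow\ \operatorname{val}_{T(|w|)}(w)\ge\theta+\gamma,
\qquad
w\notin L\ \Rightarrow\ \operatorname{val}(w)\le\theta .$$
Time and space bounds are nondecreasing and take positive integer values. Nothing is assumed about running time on nonmembers or with a dishonest prover.

An *Arthur–Merlin automaton* is the case in which Max, called Merlin, owns every state. Purely random states have a single action. A public-coin proof with error $e<1/2$ and expected time $t(n)$ meets our definition, by Markov's inequality, with
$$\theta=e,\qquad \gamma=(1-2e)/2,\qquad T=\lceil t/\gamma\rceil.$$

In a finite turn-based stochastic reachability game, Max has an optimal deterministic strategy depending only on the current configuration [1, 10]. Restricting Merlin to such *positional* strategies therefore gives the same class.

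A *game Turing machine* also has a work tape, visible to both players. For verification in time T(n) and space s(n), we count on members only those accepting plays that respect both bounds.

### 1.3 New results

**Theorem 1.** If a k-state game automaton verifies a nonregular language in time T(n), then for some $c>0$,
$$T(n)\ge 2^{c\,n^{1/(2k)}}\quad\text{for infinitely many }n.$$
In particular, **AM(ptime-2pfa) is exactly the class of regular languages.**

**Theorem 2.** Every language verified by a game Turing machine in polynomial time and space $o(\log\log n)$ is regular. The same holds for any time bound with $\log\log T(n)=O((\log n)^{c})$, where $c<1$.

The space bound is optimal, since deterministic machines recognize nonregular languages in polynomial time and $O(\log\log n)$ space [14]. The exponent in Theorem 1 is optimal up to a constant factor, even with one prover:

**Theorem 3.** For every $d\ge2$, some nonregular language has a bounded-error Arthur–Merlin automaton with O(d) states whose expected time is $2^{O(n^{1/d})}$ on every input and with every prover.

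Theorems 1 and 2 follow from a rank bound that does not involve the input length.

**Theorem 4.** Fix a k-state game automaton, an integer $T\ge1$, a real θ, and $0<\gamma\le1$. There is a matrix $R:\Sigma^*\times\Sigma^*\to\mathbb F_2$ of rank at most
$$\Lambda(k,T,\gamma)=\left(\frac{65(2k+1)^4}{\gamma}\,\ln\frac{64T}{\gamma^2}\right)^{2k}$$
such that

- $R(x,y)=1$ whenever $\operatorname{val}_T(xy)\ge\theta+\gamma$;
- $R(x,y)=0$ whenever $\operatorname{val}(xy)\le\theta$.

Section 6 gives a further consequence for verifiers with no time bound.

### 1.4 Method

Our use of invariants parallels the verification method of Ying, Yu, Feng and Duan [15], which extends that of Sharir, Pnueli and Hart [13] to quantum programs. Instead of propagating a program's state forward, one propagates an observable backward. A fixed point of this dual evolution is an *invariant*. Together with a termination condition, it certifies the expected outcome, and the least fixed point always supplies such a certificate.

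We use a backward invariant at a cut in the input. The arguments in [2, 3] describe the two sides of a cut by their forward crossing probabilities. These depend on the prover's strategy. They can certify that one strategy succeeds, but do not directly certify that all strategies fail. An invariant bounds all strategies at once. We enforce termination by discounting, as in Shapley [12].

The difficulty is precision. The head may cross the cut T times, so ordinary rounding of the invariant needs accuracy about $1/T$, which produces too many cases. Two further steps overcome this.

1. It suffices to know the **gaps between the sorted values** of the invariant up to a constant factor close to 1. Only $(\log T)^{O(k)}$ cases remain (Sections 3 and 4).
2. By Sperner's lemma, an **odd number** of these cases pass a test that the two sides of the cut can check separately. This gives the rank bound (Section 5).

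## 2. Invariants at a cut

Inequalities between vectors are coordinatewise. Adding a scalar to a vector, or applying a real function to it, is also done coordinatewise.

### 2.1 The backward operator

Fix $0<\lambda<1$ and an input w. Let C be the finite set of nonhalting configurations. Extend each $u:C\to\mathbb R$ to a function $\bar u$ by setting $\bar u(\mathrm{acc})=1$ and $\bar u(\mathrm{rej})=0$. Define
$$(Bu)(c)=(1-\lambda)\operatorname*{opt}_{\mu}\ \mathbb E_\mu\,\bar u .$$
Here μ ranges over the actions at c, viewed as distributions on successors. The operation opt is max or min according to the owner of c.

Directly from the definition,
$$u'\le u+t,\quad t\ge0\quad\Longrightarrow\quad Bu'\le Bu+(1-\lambda)t. \tag{1}$$
Thus B is monotone and is a contraction in the supremum norm. Let V be its unique fixed point. Then
$$\operatorname{val}_T(w)-\lambda T\ \le\ V(c_0)\ \le\ \operatorname{val}(w). \tag{2}$$
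To see this, let $B_0$ be the same operator with $\lambda=0$. Backward induction gives $\operatorname{val}_j(w)=(B_0^j0)(c_0)$. Induction on j gives
$$(1-\lambda)^jB_0^j0\le B^j0\le B_0^j0.$$
Finally, $B^j0$ increases to V, and $(1-\lambda)^T\ge1-\lambda T$.

Call $\varphi:\mathbb R\to\mathbb R$ *admissible* if it is concave and nondecreasing, with $\varphi(0)=0$ and $\varphi(1)\ge1$. For admissible φ,
$$B(\varphi(u))\le\varphi(Bu). \tag{3}$$
Indeed, put $\mu_\lambda=(1-\lambda)\mu+\lambda\delta_{\mathrm{rej}}$, so that $(1-\lambda)\mathbb E_\mu\bar u=\mathbb E_{\mu_\lambda}\bar u$. Jensen's inequality gives
$$\mathbb E_{\mu_\lambda}\overline{\varphi(u)}
\le\mathbb E_{\mu_\lambda}\varphi(\bar u)
\le\varphi\big(\mathbb E_{\mu_\lambda}\bar u\big).$$
Since φ is nondecreasing, it commutes with finite maxima and minima. This proves (3).

### 2.2 Restriction to the cut

Write $w=xy$ and put $m=2k$. The *ports* are the configurations with the head in cell $|x|$ or cell $|x|+1$. Using a fixed order of Q, number those in cell $|x|$ by $1,\dots,k$ and the others by $k+1,\dots,m$.

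For $z\in\mathbb R^m$, define $B^zu$ to equal z on the ports and Bu elsewhere. The operator $B^z$ is a monotone contraction. Let $U^z$ be its fixed point. Iterating $B^z$ shows that
$$B^zu\le u\quad\Longrightarrow\quad U^z\le u. \tag{4}$$
Define
$$F_i(z)=(BU^z)(\text{port }i),\qquad f(z)=U^z(c_0).$$
Let $v\in\mathbb R^m$ be the restriction of V to the ports. Then $U^v=V$, so
$$F(v)=v,\qquad f(v)=V(c_0).$$

**Lemma 5.**

(a) The functions $f,F_1,\dots,F_k$ depend only on x. The functions $F_{k+1},\dots,F_m$ depend only on y.

(b) If $z'\le z+t$ with $t\ge0$, then $f(z')\le f(z)+t$ and $F(z')\le F(z)+(1-\lambda)t$.

(c) If $z\in[0,1]^m$, then $0\le F(z)\le1-\lambda$.

(d) If φ is admissible, then $F(\varphi(z))\le\varphi(F(z))$.

(e) If $F(z)\ge z$, then $v\ge z$. If $F(z)\le z+\delta$ with $\delta\ge0$, then $v\le z+\delta/\lambda$.

*Proof.* (a) Once the port values are fixed, the equations for $U^z$ split into two independent systems. The system to the left of the ports reads only $\vdash x$, and the system to the right reads only $y\dashv$. The initial configuration is a port or belongs to the left system. A port in cell $|x|$ reads the last symbol of $\vdash x$, and each of its nonhalting successors is a port or belongs to the left system. The other ports are symmetric.

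(b) By (1), $B^{z'}(U^z+t)\le U^z+t$. Hence $U^{z'}\le U^z+t$ by (4). Evaluate at $c_0$ for the first claim, and apply (1) again for the second.

(c) The operator $B^z$ preserves $[0,1]^C$, so $0\le U^z\le1$.

(d) Put $u=\varphi(U^z)$. It equals $\varphi(z)$ on the ports. Off the ports, (3) gives $Bu\le\varphi(BU^z)=u$. Therefore $U^{\varphi(z)}\le u$ by (4), and
$$BU^{\varphi(z)}\le Bu\le\varphi(BU^z).$$
Now evaluate at the ports.

(e) Suppose $F(z)\le z+\delta$. Let t be the least nonnegative number with $v\le z+t$. By (b),
$$v=F(v)\le z+\delta+(1-\lambda)t.$$
Thus $t\le\delta+(1-\lambda)t$, which gives $t\le\delta/\lambda$.

Suppose instead that $F(z)\ge z$. Let t be the least nonnegative number with $z\le v+t$. Then $z\le F(z)\le v+(1-\lambda)t$, which forces $t=0$. ∎

Part (e) is the form of the invariant method that we use.

## 3. Combining invariants by concave rescaling

Let π be a permutation of $\{1,\dots,m\}$. Call z *π-ordered* if
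$$0<z_{\pi(1)}<\dots<z_{\pi(m)}<1.$$
With the conventions $z_{\pi(0)}=0$ and $z_{\pi(m+1)}=1$, its *gaps* are
$$g_j(z)=z_{\pi(j+1)}-z_{\pi(j)},\qquad 0\le j\le m.$$

The next lemma allows each invariant inequality to be checked at a different point. The loss K caused by the differences between the points does not depend on λ.

**Lemma 6.** Let $\kappa\ge1$, $K=\kappa^{2m+2}$ and $\delta\ge0$. Suppose that $z^0,\dots,z^m$ are π-ordered and that, for $1\le i\le m$ and $0\le j\le m$,
$$\kappa^{-1}\le\frac{g_j(z^0)}{g_j(z^i)}\le\kappa,
\qquad F_i(z^i)\le z^i_i+\delta .$$
Then $v\le Kz^0+K\delta/\lambda$.

*Proof.* Define $\xi\in\mathbb R^m$ by
$$\xi_{\pi(r)}=\sum_{j=0}^{r-1}\kappa^{2(m-j)+1}g_j(z^0).$$
Clearly $\xi\le Kz^0$.

Fix $i\ge1$. Let $\varphi_i$ be the continuous piecewise linear function with $\varphi_i(0)=0$ whose slope on $[z^i_{\pi(j)},z^i_{\pi(j+1)}]$ is
$$s_j=\kappa^{2(m-j)+1}\,\frac{g_j(z^0)}{g_j(z^i)} .$$
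Extend its first and last pieces linearly to all of $\mathbb R$. By construction, $\varphi_i(z^i)=\xi$.

The hypothesis on the gaps gives
$$\kappa^{2(m-j)}\le s_j\le\kappa^{2(m-j)+2}.$$
Consequently $K\ge s_0\ge s_1\ge\dots\ge s_m\ge1$. So $\varphi_i$ is admissible and K-Lipschitz. By Lemma 5(d),
$$F_i(\xi)=F_i(\varphi_i(z^i))\le\varphi_i(F_i(z^i))
\le\varphi_i(z^i_i+\delta)\le\xi_i+K\delta .$$
This holds for every i with the same vector ξ. Lemma 5(e) now gives $v\le\xi+K\delta/\lambda$. ∎

## 4. A mesh with logarithmic side length

Fix $0<\varepsilon\le1$ and put
$$\rho=(1+\varepsilon/2)^{1/(4m+4)},\qquad
M=\left\lceil\frac{16(m+1)^2}{\varepsilon}\ln\frac{8}{\varepsilon\lambda}\right\rceil,\qquad
\eta=\rho^{-M/(m+1)} .$$
Since $\ln(1+\varepsilon/2)\ge\varepsilon/4$, we have
$$\eta\le\varepsilon\lambda/8. \tag{5}$$

Let $G=\{0,\dots,M\}^m$. We use the standard Freudenthal–Kuhn triangulation of $[0,M]^m$ [9]. Its m-dimensional simplices, which we call *cells*, have vertex sets
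$$b,\quad b+e_{\omega(1)},\quad b+e_{\omega(1)}+e_{\omega(2)},\quad\dots,\quad b+e_{\omega(1)}+\dots+e_{\omega(m)} .$$
Here $b\in\{0,\dots,M-1\}^m$, the $e_i$ are the unit vectors, and ω is a permutation. There are $M^m m!$ cells.

We map G into $[0,1]^m$ by exponentiating gaps. Say that π *sorts* $a\in G$ if $a_{\pi(1)}\le\dots\le a_{\pi(m)}$. For such π, set $a_{\pi(0)}=0$ and $a_{\pi(m+1)}=M$, and define
$$h_j(a)=a_{\pi(j+1)}-a_{\pi(j)},\qquad Z(a)=\sum_{j=0}^m\rho^{h_j(a)}.$$
The numbers $h_j(a)$ are nonnegative, sum to M, and do not depend on the sorting permutation. Put
$$\Psi(a)_{\pi(r)}=\frac{\sum_{j<r}\big(\rho^{h_j(a)}-1\big)}{Z(a)-(m+1)},
\qquad
\Psi_\pi(a)_{\pi(r)}=\frac{\sum_{j<r}\rho^{h_j(a)}}{Z(a)} .$$

Equal coordinates of a give equal coordinates of $\Psi(a)$, so $\Psi(a)$ does not depend on π. Moreover,
$$a_i=0\Rightarrow\Psi(a)_i=0,\qquad a_i=M\Rightarrow\Psi(a)_i=1. \tag{6}$$
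The auxiliary point $\Psi_\pi(a)$ is π-ordered, with gaps $\rho^{h_j(a)}/Z(a)$.

**Lemma 7.**

(a) If π sorts a, then $\|\Psi_\pi(a)-\Psi(a)\|_\infty\le\eta$.

(b) For each cell, some permutation π sorts all its vertices. For any two of its vertices $a,a'$ and every j,
$$\rho^{-2}\le\frac{g_j(\Psi_\pi(a))}{g_j(\Psi_\pi(a'))}\le\rho^2 .$$

*Proof.* (a) Put $t=(m+1)/Z(a)$. The arithmetic–geometric mean inequality gives $t\le\eta$. The claim follows from the identity
$$\Psi_\pi(a)_{\pi(r)}=(1-t)\,\Psi(a)_{\pi(r)}+t\,\frac r{m+1},$$
since $\Psi(a)_{\pi(r)}$ and $r/(m+1)$ both lie in $[0,1]$.

(b) Order the coordinates by increasing $b_i$. Among ties, put first the coordinate that is incremented later. This order sorts every vertex of the cell.

Either $a-a'$ or $a'-a$ is a 0–1 vector. Hence $|h_j(a)-h_j(a')|\le1$ for every j. So each of $\rho^{h_j}$ and Z changes by a factor between $\rho^{-1}$ and ρ. ∎

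For the input xy, label the points of G by
$$\ell(a)=\max\Big(\{0\}\cup\{\,i: F_i(\Psi(a))<\Psi(a)_i\,\}\Big).$$
Call a cell *complete* if its vertices carry all the labels $0,\dots,m$. Every complete cell determines $V(c_0)$ to within ε.

**Lemma 8.** If $a^0,\dots,a^m$ are the vertices of a cell and $\ell(a^i)=i$ for every i, then
$$V(c_0)-\varepsilon\le f(\Psi(a^0))\le V(c_0).$$

*Proof.* Label 0 means that $F(\Psi(a^0))\ge\Psi(a^0)$. By Lemma 5(e), $\Psi(a^0)\le v$.

Choose π as in Lemma 7(b), and put $z^i=\Psi_\pi(a^i)$. For $i\ge1$, label i implies $F_i(\Psi(a^i))<\Psi(a^i)_i$. The map F is 1-Lipschitz by Lemma 5(b). Lemma 7(a) therefore gives
$$F_i(z^i)\le z^i_i+2\eta .$$

Apply Lemma 6 with $\kappa=\rho^2$ and $\delta=2\eta$. Then $K=1+\varepsilon/2\le3/2$. Using $z^0\le1$, Lemma 7(a) and (5), we obtain
$$v\le z^0+\frac\varepsilon2+\frac{3\eta}\lambda
\le\Psi(a^0)+\frac\varepsilon2+\frac{4\eta}\lambda
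\le\Psi(a^0)+\varepsilon .$$
Thus $\Psi(a^0)\le v\le\Psi(a^0)+\varepsilon$. Now use Lemma 5(b) and $f(v)=V(c_0)$. ∎

## 5. From parity to rank

**Lemma 9.** The number of complete cells is odd.

*Proof.* By (6) and Lemma 5(c), the labelling satisfies
$$a_i=0\Rightarrow\ell(a)\ne i,\qquad a_i=M\Rightarrow\ell(a)\ge i. \tag{7}$$
Every labelling $G\to\{0,\dots,m\}$ satisfying (7) has an odd number of complete cells. This is Kuhn's cubical form of Sperner's lemma [9]. We recall the induction on m, whose base case $m=0$ is trivial.

Call a facet of a cell a *door* if its labels are exactly $0,\dots,m-1$. A complete cell has one door, and every other cell has zero or two. An interior door belongs to two cells, and a boundary door belongs to one. So the number of complete cells has the same parity as the number of boundary doors.

A door cannot lie in a face $a_i=M$, where label 0 is absent. It cannot lie in a face $a_i=0$ with $i<m$, where label i is absent. The boundary doors are therefore exactly the complete cells of the face $a_m=0$. That face carries the standard triangulation in dimension $m-1$, with labels in $\{0,\dots,m-1\}$ satisfying (7). The induction hypothesis applies. ∎

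**Proof of Theorem 4.** Take $\lambda=\gamma/(2T)$ and $\varepsilon=\gamma/4$. The mesh and the map Ψ do not depend on x or y.

Let $\tau=(a^0,\dots,a^m)$ range over all orderings of the vertices of all cells. Consider the condition
$$\ell(a^i)=i\ \text{ for all }0\le i\le m,\qquad\text{and}\qquad f(\Psi(a^0))>\theta. \tag{8}$$

The statement $\ell(a)=i$ says that $F_j(\Psi(a))\ge\Psi(a)_j$ for every $j>i$ and, if $i\ge1$, that $F_i(\Psi(a))<\Psi(a)_i$. Thus (8) is a conjunction of inequalities. Each involves just one of the functions $f,F_1,\dots,F_m$, evaluated at a fixed point of the cube.

By Lemma 5(a), each inequality depends only on x or only on y. The indicator of (8) is therefore a product $\alpha_\tau(x)\beta_\tau(y)$ of 0–1 functions. Define
$$R(x,y)=\sum_\tau\alpha_\tau(x)\beta_\tau(y)\pmod 2 .$$

Suppose $\operatorname{val}(xy)\le\theta$. Then $V(c_0)\le\theta$ by (2). By Lemma 8, no τ satisfies (8), so $R(x,y)=0$.

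Suppose $\operatorname{val}_T(xy)\ge\theta+\gamma$. Then $V(c_0)-\varepsilon\ge\theta+\gamma/4$ by (2). By Lemma 8, each complete cell contributes exactly one τ satisfying (8). Other cells contribute none. Lemma 9 gives $R(x,y)=1$.

Finally, the rank of R is at most the number of choices of τ, which is
$$M^m\,m!\,(m+1)!\le\big((m+1)^2M\big)^m .$$
Our parameters give $M\le65(m+1)^2\gamma^{-1}\ln(64T/\gamma^2)$. Substituting $m=2k$ proves the theorem. ∎

## 6. The lower bounds

Let χ be the characteristic function of L. The *Hankel matrix* $H_n$ is the matrix $(\chi(xy))_{|x|,|y|\le n}$ over $\mathbb F_2$. A linear rank bound for nonregular languages is also used in [2]. We include a proof of the version we need.

**Lemma 10.** If L is nonregular, then $\operatorname{rank}H_n>n/2$ for infinitely many n.

*Proof.* Write $\chi_x(y)=\chi(xy)$. Call a pair $(i,j)$ *new* if some $\chi_x$ with $|x|=i$ lies outside the span of the $\chi_{x'}$ with $|x'|<i$, when all these functions are restricted to words of length at most j.

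If $(i,j)$ is new, then so is $(i,j+1)$. If also $i\ge1$, then $(i-1,j+1)$ is new. The reason is that a relation $\chi_u=\sum c_{u'}\chi_{u'}$ on words of length at most $j+1$ gives, for each letter a, the relation $\chi_{ua}=\sum c_{u'}\chi_{u'a}$ on words of length at most j.

Hence, if $(i,j)$ is new, then $(i',i+j)$ is new for every $0\le i'\le i$. Each of these row lengths increases the rank, so
$$\operatorname{rank}H_{i+j}\ge i+1. \tag{9}$$

For every i, some pair $(i,j)$ is new. Suppose not, and take any x of length i. One of the finitely many linear combinations of shorter rows agrees with $\chi_x$ up to arbitrarily large lengths, and hence everywhere. By appending letters, we see that all rows lie in the finite span of $\{\chi_{x'}:|x'|<i\}$. Then L is regular by the Myhill–Nerode theorem, a contradiction.

Fix i, and take the least j for which $(i,j)$ is new. There is a linear combination g of rows of length at most i that vanishes on all words shorter than j, but has $g(y)=1$ for some y of length j.

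For $0\le t\le j$, write $y=p_ts_t$ with $|p_t|=t$. The matrix $\big(g(p_ts_{t'})\big)_{t,t'}$ is triangular with ones on its diagonal. Its rows are linear combinations of rows of $H_{i+j}$, restricted to the columns $s_0,\dots,s_j$. Therefore
$$\operatorname{rank}H_{i+j}\ge j+1. \tag{10}$$

For $n=i+j$, inequalities (9) and (10) give $\operatorname{rank}H_n>n/2$. Since i was arbitrary, there are infinitely many such n. ∎

**Proof of Theorem 1.** Apply Theorem 4 with deadline $T(2n)$. Then $H_n$ is a submatrix of R. By Lemma 10, $n/2<\Lambda(k,T(2n),\gamma)$ for infinitely many n. For these n,
$$\ln T(2n)>\frac{\gamma\,(n/2)^{1/(2k)}}{65(2k+1)^4}-\ln\frac{64}{\gamma^2}.$$
This proves the time bound, so every language in AM(ptime-2pfa) is regular. Conversely, a deterministic automaton recognizes any regular language in linear time. ∎

**Proof of Theorem 2.** Fix n. Modify the machine so that it rejects when it tries to use more than $s(2n)$ work cells, and store the bounded work tape in the finite control. The result is a game automaton with
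$$k=2^{O(s(2n))}=(\log n)^{o(1)}$$
states.

The modification cannot increase the value of any input. It preserves completeness on members of length at most 2n. Theorem 4 therefore gives
$$\operatorname{rank}H_n\le\Lambda(k,T(2n),\gamma)
\le\exp\Big(O\big(k(\log k+(\log n)^c+1)\big)\Big)=n^{o(1)}.$$
By Lemma 10, the language is regular. ∎

The rank bound also restricts verifiers with no deadline. For these, completeness means only that $\operatorname{val}(w)\ge\theta+\gamma$.

**Corollary 11.** If a k-state game automaton verifies L with no time bound, then $\operatorname{rank}H_n=O(n^{2k})$. Neither the binary palindromes nor their complement can be verified by a game Turing machine in space $o(\log n)$, whatever its running time.

*Proof.* Let p be the least positive transition probability. An input w of length at most 2n has at most $N=k(2n+2)$ nonhalting configurations. Fix an optimal positional strategy σ for Max [1, 10].

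Put $W_0=\{\mathrm{acc}\}$. Obtain $W_{r+1}$ from $W_r$ by adding each configuration at which every action consistent with σ enters $W_r$ with positive probability. The sets stabilize at $W=W_N$. From W, acceptance occurs within N steps with probability at least $p^N$, whatever Min does. From outside W, Min can keep the play outside W forever.

Take any strategy of Min, and change it so that it prevents acceptance once the play is outside W. This cannot increase the probability of acceptance by any deadline. The probability of eventual acceptance is still at least $\operatorname{val}(w)$, because σ is optimal. Acceptance after time jN now has probability at most $(1-p^N)^j$. Thus
$$\operatorname{val}_{jN}(w)\ge\operatorname{val}(w)-(1-p^N)^j .$$

Choose $j=\lceil p^{-N}\ln(2/\gamma)\rceil$. Theorem 4 applies with gap $\gamma/2$ and deadline $T=jN$. Since $\ln T=O(kn)$, we get
$$\operatorname{rank}H_n\le\big(O(k^5n)\big)^{2k},$$
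where the implied constant depends only on p and γ. This proves the first claim.

For space $o(\log n)$, truncating the work tape as before gives $k=n^{o(1)}$, and hence rank at most $2^{n^{o(1)}}$. For palindromes, $H_n$ contains a $2^n\times2^n$ permutation matrix. Complementing the language changes the rank by at most one. ∎

## 7. Optimality of the exponent

**Proof of Theorem 3.** We use a race between unlikely events, in the manner of Freivalds [5].

*The language.* The alphabet is $\{0,\dots,d\}$. A *0-block* is the letter 0. For $r\ge1$, an *r-block* consists of one or more $(r-1)$-blocks followed by the letter r. Thus a d-block lists, in postorder, a tree whose leaves all have depth d. Each nonzero letter marks an internal node, whose *degree* is its number of children.

Let $L_d$ be the set of d-blocks whose internal nodes do not all have the same degree.

A word is a d-block exactly when it starts with 0, ends with its only d, and has every letter $r<d$ followed by 0 or $r+1$. A deterministic automaton checks this with O(d) states. The d-blocks outside $L_d$ have lengths $1+i+\dots+i^d$ for $i\ge1$. This set of lengths is not ultimately periodic, so $L_d$ is nonregular.

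*The verifier.* At a node X marked by the letter r, Arthur can run an experiment that succeeds with probability $256^{-\deg X}$. He scans left to the previous letter that is at least r, or to the endmarker. He tosses eight coins at each letter $r-1$ and requires all of them to be heads. This uses O(1) states for each r. A single right-to-left sweep can run the experiment at every node of level r.

Merlin selects a node by stopping a left-to-right sweep at a nonzero letter. If he does not stop it, the root is selected.

Arthur first rejects any input that is not a d-block. He then repeats the following round until he halts.

1. Merlin selects a node X. Arthur accepts with probability $256^{-\deg X}/16$.
2. Merlin selects a node Y. Arthur rejects with probability $256^{-\deg Y}$.
3. Arthur performs a fair random walk from cell 1 until he reaches an endmarker. He reaches the right endmarker with probability $1/(n+1)$. In that case he visits every internal node Z, using d sweeps, and rejects at each with probability $256^{-\deg Z-1}$.

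The verifier has O(d) states.

*Analysis.* Let i be the least degree, and put $\beta=256^{-i}$. There are at most n internal nodes. So step 3, when reached, rejects with probability between $\beta/(256(n+1))$ and $\beta/256$.

With any prover, a round therefore halts with probability at least $\beta/(256(n+1))$. For fixed d, a round takes O(n) expected steps. The tree has at least $i^d$ leaves, so $i\le n^{1/d}$. The total expected time is
$$O\big(n^2\,256^{\,n^{1/d}}\big)=2^{O(n^{1/d})}.$$

If all degrees equal i, each round accepts with probability $\beta/16$. It rejects with probability at least $(1-\beta/16)\beta\ge15\beta/16$, whatever Merlin does. The overall acceptance probability is at most $1/16$.

If the degrees are not all equal, Merlin always selects X of degree i and Y of larger degree. Each round then accepts with probability $\beta/16$ and rejects with probability at most $\beta/128$. The overall acceptance probability is at least $8/9$. ∎
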